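# Real flow roots are bounded, and Royle's conjecture holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flow polynomial of every bridgeless graph is positive at every real $q\ge10^9$. More generally, the real roots of characteristic polynomials are bounded in a minor-closed class of matroids if and only if the class omits some line $U_{2,n}$ and some clique $M(K_n)$. This proves a conjecture of Royle. The main counting lemma also shows that an irredundant hyperplane cover of $\mathbb F_q^n$ whose normals span has more than $n\sqrt q/30$ members.

## 1. Introduction

The characteristic polynomial of a matroid $M$ with ground set $E$ and rank function $r$ is
$$\chi_M(q)=\sum_{D\subseteq E}(-1)^{|D|}q^{\,r(E)-r(D)}.$$
If $M$ is the cographic matroid of a graph $G$, this is the flow polynomial $F(G,q)$. Seymour's 6-flow theorem [14] gives $F(G,q)>0$ for every bridgeless $G$ and every *integer* $q\ge6$. It says nothing about other real $q$.

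### Previous results

Welsh conjectured that bridgeless graphs have no real flow roots above 4. Haggard, Pearce and Royle [6] disproved this. Jacobsen and Salas [9] found roots above 5 and conjectured that there are none in $[6,\infty)$.

Whether *any* absolute upper bound exists has remained open [1, 2]. The best known bound is $2\log_2 n$ for graphs on $n$ vertices; see Jackson [8]. Dong's survey [2] notes that no interval $(a,b)$ with $4<a<b$ was known to be free of flow roots.

More generally, Royle [13] conjectured that the real roots of $\chi_M$ are bounded above in every minor-closed class of matroids representable over a fixed finite field, provided the class does not contain all graphic matroids. This was known for graphic matroids (Thomassen [15], Woodall [16]) and for classes of bounded tree-width (Chun, Hall, Merino and Noble [1]).

Both cases follow from an identity of Oxley [12], which applies when every nonempty simple member of the class has a cocircuit of bounded size. Cographic matroids lack this property, because cubic graphs can have arbitrarily large girth.

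### New results

**Theorem 1.** For every bridgeless graph $G$ and every real $q\ge10^9$, we have $F(G,q)>0$.

**Theorem 2.** Let $d\ge1$, and let $\mathcal M$ be a minor-closed class in which every simple matroid satisfies $|E(M)|\le d\,r(M)$. Then $\chi_M(q)>0$ for every loopless $M\in\mathcal M$ and every real $q\ge2(25d)^{2d}$.

**Corollary 3.** The real roots of the characteristic polynomials of the loopless members of a minor-closed class are bounded above if and only if the class omits some $U_{2,n}$ and some $M(K_n)$. In particular, Royle's conjecture is true.

We do not obtain the conjectured constant 6 in Theorem 1.

The method has a second application. A cover is *irredundant* if no proper subfamily is a cover.

**Theorem 4.** Let $q$ be a prime power and $n\ge 1$. If $m$ affine hyperplanes form an irredundant cover of $\mathbb F_q^n$ and their normals span, then $m>n\sqrt q/30$.

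The best earlier bounds I know are due to Nagy, Pach and Tomon [10, 11]. In those, the coefficient of $n$ grows at most logarithmically in $q$.

### Method

The starting point is the linear-programming method that Hušek and Šámal [7] used to count circuit double covers. They encode the unknown part of a graph by a nonnegative vector, forget that this vector comes from a graph, and certify a reduction inequality on the whole cone of such vectors.

Here the vector records the values of the characteristic polynomial on proper minors, so it is nonnegative by induction. We keep only this nonnegativity and one family of linear equations, and prove a reduction inequality on the resulting cone (Proposition 5). Reducing short cycles, as in [7], is not enough. Our reducible configuration has unbounded size, and its certificate is built recursively.

Several other ideas influenced the proof. The ratio induction is modelled on the proof of the Lovász local lemma. Contracting a flat so that the remaining elements are rarely spanned was suggested by [4], and our potential resembles a Hrushovski predimension. Counting sets by assigning them disjoint events of controlled weight was suggested by the cutset count of Easo, Severo and Tassion [3].

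Apart from elementary matroid theory, the only external result used is the Growth Rate Theorem, and only for Corollary 3.

## 2. The reduction inequality

We write $X+e$ for $X\cup\{e\}$ and $X-e$ for $X\setminus\{e\}$. Fix real numbers $d\ge1$ and $x,h>0$ with
$$\frac1h+\log_2(1+x)<\frac1d,\tag{1}$$
and put
$$\Lambda=1+\frac8x,\qquad\theta=\Lambda^{-h}.$$
Given $w:2^E\to\mathbb R$ and disjoint sets $K,S\subseteq E$, define
$$Y(K,S)=\sum_{D\subseteq S}(-1)^{|D|}w(K\cup D),\qquad Z(S)=Y(\emptyset,S).$$
For flows, $Y(K,S)$ plays the role of the probability that a random flow vanishes on $K$ and is nowhere zero on $S$.

**Proposition 5.** Let $M$ be a matroid on $E\neq\emptyset$ with $|E|\le d\,r(E)$. There is a flat $N_0\ne E$ with the following property. Suppose that $0<z\le\theta/2$ and that $w$ satisfies

- **(A)** $w(D+e)=z\,w(D)$ whenever $e\notin\operatorname{cl}(D)$;
- **(B)** $Y(K,S)\ge0$ for all disjoint $K,S$ with $S\ne E$.

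Then
$$Z(E)\ge(1-1/\Lambda)^{|E\setminus N_0|}\,Z(N_0).$$

We prove this in Sections 3 and 4. First we deduce the results on roots.

**Proof of Theorems 1 and 2.** Let $\mathcal M$ be as in Theorem 2, let $x,h$ satisfy (1), and let $q\ge2\Lambda^h$. We show by induction on $|E|$ that $\chi_M(q)>0$ for every loopless $M\in\mathcal M$.

The empty matroid has polynomial 1, and deleting one of two parallel elements does not change the polynomial. So we may assume that $M$ is simple and nonempty. Put $z=1/q$ and $w(D)=q^{-r(D)}$. Then (A) holds, and
$$Y(K,S)=q^{-r(K\cup S)}\chi_{(M/K)|S}(q).$$
If $S\neq E$, then $(M/K)|S$ is a smaller member of $\mathcal M$. Its polynomial is zero if it has a loop, and is otherwise positive at $q$ by induction. Thus (B) holds.

The matroid $M|N_0$ is smaller and loopless, so $Z(N_0)>0$. Proposition 5 now gives $\chi_M(q)=q^{r(E)}Z(E)>0$.

For Theorem 2, take $h=2d$ and $x=1/(3d)$. Then $\log_2(1+x)\le x/\ln2<1/(2d)$, so (1) holds. Also $\Lambda=24d+1\le25d$.

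For Theorem 1, note that the cographic matroid of $G$ is loopless exactly when $G$ is bridgeless. If it is simple, then $G$ has no edge cut of size 1 or 2. A component with $n\ge2$ vertices and $m$ edges then has $m\ge3n/2$, so it contributes rank $m-n+1\ge m/3$. A one-vertex component with $m$ edges contributes rank $m$.

We may therefore take $d=3$. Choose $h=4$ and $x=1/17$. Condition (1) holds because $(18/17)^{12}<2$. Finally,
$$2\Lambda^h=2\cdot137^4=704{,}550{,}722<10^9.\qquad\square$$

**Proof of Corollary 3.** For $n\ge2$, the polynomials of $U_{2,n}$ and $M(K_n)$ both vanish at $n-1$. This proves necessity.

The Growth Rate Theorem of Geelen, Kung and Whittle [5] implies the following. If a minor-closed class contains neither all simple rank-2 matroids nor all graphic matroids, then there is a constant $d$ such that its simple members satisfy $|E(M)|\le d\,r(M)$. Theorem 2 then gives sufficiency.

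Royle's conjecture follows because $U_{2,s+2}$ is not representable over $\mathrm{GF}(s)$. $\square$

## 3. Stable flats

In this section $M$ is any matroid and $x>0$ is arbitrary. For $X\subseteq E$, put
$$I(X)=\sum_{J\text{ independent in }M/X}x^{|J|},\qquad\delta(X)=r(X)+\log_2I(X).$$
Both quantities depend only on $\operatorname{cl}(X)$. The function $I$ is nonincreasing, so $\delta(X+e)\le\delta(X)+1$. Also
$$\delta(E)=r(E),\qquad\delta(\emptyset)\le|E|\log_2(1+x).\tag{2}$$

Call a flat $N$ **stable** if $\delta(X)\ge\delta(N)$ for every $X\supseteq N$.

**Lemma 6.** For every $L\subseteq E$ and $e\in E$, there is a stable flat $L'\supseteq L+e$ with $\delta(L')\le\delta(L)+1$.

*Proof.* Minimize $\delta$ over the flats containing $L+e$. $\square$

For a flat $N$ and $T\subseteq E\setminus N$, let $\mathcal B_N(T)$ be the family of sets $B\subseteq E\setminus(N\cup T)$ such that every connected component of $(M/N)|(T\cup B)$ meets $T$. This family contains $\emptyset$.

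**Lemma 7.** If $N$ is stable, then for every $T\subseteq E\setminus N$,
$$\sum_{B\in\mathcal B_N(T)}(x/4)^{|B|}\le2^{|T|}.$$

*Proof.* Write $M'=M/N$, with rank function $\rho$. Let $\mathcal J(T)$ be the family of sets $J\subseteq E\setminus(N\cup T)$ such that $J$ is independent in $M'$ and $(M'/T)|J$ has no coloops. This family also contains $\emptyset$.

*Step 1: counting $\mathcal J(T)$.* Let $J\in\mathcal J(T)$, and let $R$ be independent in $M'/(T\cup J)$. Then $J\cup R$ is independent in $M'$. Moreover, $R$ is exactly the set of coloops of $(M'/T)|(J\cup R)$, so $J\cup R$ determines the pair $(J,R)$. Hence
$$\sum_{J\in\mathcal J(T)}x^{|J|}\,I(N\cup T\cup J)\le I(N).$$
Stability gives $I(N\cup T\cup J)\ge2^{-|T|-|J|}I(N)$. Therefore
$$\sum_{J\in\mathcal J(T)}(x/2)^{|J|}\le2^{|T|}.\tag{3}$$

*Step 2: removing a layer.* We claim that every nonempty $B\in\mathcal B_N(T)$ contains a nonempty $J\in\mathcal J(T)$ with $B\setminus J\in\mathcal B_N(J)$.

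Choose a basis $W$ of $M'|B$. Let $J$ consist of the elements of $W$ that are not coloops of $(M'/T)|W$. Then $J\in\mathcal J(T)$.

Suppose that a component $R$ of $M'|B$ misses $J$. The sets $W\cap R$ and $W\setminus R$ are bases of $R$ and $B\setminus R$, respectively. Every element of $W\cap R$ is a coloop of $(M'/T)|W$. Thus
$$\rho(T\cup B)=\rho(T\cup W)=\rho\bigl(T\cup(W\setminus R)\bigr)+|W\cap R|=\rho\bigl(T\cup(B\setminus R)\bigr)+\rho(R).$$
So $R$ is a nonempty union of components of $M'|(T\cup B)$ that misses $T$, a contradiction. Hence every component of $M'|B$ meets $J$, which proves the claim.

*Step 3: summing.* Let $\sigma_k(T)$ be the sum in the lemma restricted to $|B|\le k$. We prove $\sigma_k(T)\le2^{|T|}$ for all $T$ by induction on $k$. We have $\sigma_0(T)=1$. For $k\ge1$, Step 2, the induction hypothesis and (3) give
$$\sigma_k(T)\le1+\sum_{\emptyset\ne J\in\mathcal J(T)}(x/4)^{|J|}\sigma_{k-1}(J)\le\sum_{J\in\mathcal J(T)}(x/2)^{|J|}\le2^{|T|}.\qquad\square$$

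## 4. Proof of Proposition 5

### 4.1 Two linear inequalities

Assume (A) and (B). For $f\notin K\cup S$, the definition of $Y$ gives
$$Y(K,S)=Y(K+f,S)+Y(K,S+f).\tag{4}$$
By (B), it follows that
$$Y(K+f,S)\le Y(K,S)\qquad\text{if }S+f\ne E.\tag{5}$$

For a $\{0,1\}$-valued set function $s$, put $\hat s(B)=\sum_{D\subseteq B}(-1)^{|B\setminus D|}s(D)$. We use three elementary facts.

- We have $s(D)=\sum_{B\subseteq D}\hat s(B)$.
- If $B\neq\emptyset$, then $|\hat s(B)|\le2^{|B|-1}$.
- If $\hat s(B)\ne0$, then every $f\in B$ is *pivotal*: there is $D\subseteq B-f$ with $s(D)\ne s(D+f)$.

**Lemma 8.** Let $N$ be a flat, let $K'\subseteq N$ and $e\notin N$, and put $K=K'+e$. For every $S$ disjoint from $K$,
$$Y(K,S)\le zY(K',S)+\sum_B2^{|B|-1}\max\bigl\{Y(K\cup B,S\setminus B),\ zY(K'\cup B,S\setminus B)\bigr\},$$
where the sum is over the nonempty $B\in\mathcal B_N(\{e\})$ with $B\subseteq S$.

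*Proof.* For $D\subseteq S$, let $s(D)=1$ if $e\in\operatorname{cl}(N\cup D)$, and let $s(D)=0$ otherwise. By (A), the difference $w(K\cup D)-zw(K'\cup D)$ vanishes when $s(D)=0$. Consequently,
$$\begin{aligned}
Y(K,S)-zY(K',S)&=\sum_{D\subseteq S}(-1)^{|D|}s(D)\bigl[w(K\cup D)-zw(K'\cup D)\bigr]\\
&=\sum_{B\subseteq S}(-1)^{|B|}\hat s(B)\bigl[Y(K\cup B,S\setminus B)-zY(K'\cup B,S\setminus B)\bigr].
\end{aligned}$$

We have $\hat s(\emptyset)=0$. If $\hat s(B)\ne0$, then each $f\in B$ is pivotal. Hence $B\cap N=\emptyset$, and each $f\in B$ lies together with $e$ in a circuit of $M/N$ contained in $B+e$. So $B\in\mathcal B_N(\{e\})$.

Both terms in the last bracket are nonnegative by (B), so the absolute value of their difference is at most their maximum. $\square$

### 4.2 The flat $N_0$

Choose a flat $N_0$ that minimizes $\delta(X)-|X|/h$ over all flats $X$. By (1) and (2), the minimum is at most
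$$|E|\log_2(1+x)<\frac{|E|}d-\frac{|E|}h\le\delta(E)-\frac{|E|}h.$$
Hence $N_0\ne E$. Every flat $L\supseteq N_0$ satisfies
$$h\bigl(\delta(L)-\delta(N_0)\bigr)\ge|L\setminus N_0|.$$
In particular, $N_0$ is stable. It also follows that, for every flat $L\supseteq N_0$ and every set $S\supseteq N_0$,
$$\Psi(L,S):=h\bigl(\delta(L)-\delta(N_0)\bigr)-|L\setminus S|\ \ge\ 0.\tag{6}$$

Call a set $K$ **admissible** if it has an ordering $e_1,\dots,e_k$ such that, for each $i$, some stable flat contains $N_0\cup\{e_1,\dots,e_{i-1}\}$ but not $e_i$. Subsets of admissible sets are admissible.

**Lemma 9.** Let $K$ be admissible, let $L\supseteq N_0\cup K$ be a stable flat, and let $B\subseteq E\setminus K$. There are a set $B^*\subseteq B$ and a stable flat $L^*\supseteq L\cup B$ such that $K\cup B^*$ is admissible and
$$\delta(L^*)\le\delta(L)+|B^*|.$$

*Proof.* Start with $B^*=\emptyset$ and the flat $L$, and examine the elements $b\in B$ in turn. If $b$ lies in the current flat, do nothing. Otherwise add $b$ to $B^*$ and append it to the ordering; the current flat witnesses admissibility. Then use Lemma 6 to enlarge the current flat to a stable flat containing $b$. This increases $\delta$ by at most 1. $\square$

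### 4.3 The induction

**Claim.** Let $N_0\subseteq S\subsetneq E$, let $K\subseteq E\setminus S$ be admissible, and let $L\supseteq N_0\cup K$ be a stable flat. Then
$$Y(K,S)\le\theta^{|K|}\Lambda^{\Psi(L,S)}Z(S).\tag{7}$$

We first note that the Claim for a given $S$ implies
$$Z(S+e)\ge(1-1/\Lambda)Z(S)\qquad\text{for every }e\notin S.\tag{8}$$
Indeed, $\{e\}$ is admissible, with witness $N_0$. Lemma 6 gives a stable flat $L\supseteq N_0+e$ with $\delta(L)\le\delta(N_0)+1$. Since $e\in L\setminus S$, we have $\Psi(L,S)\le h-1$. Thus (7) gives $Y(\{e\},S)\le Z(S)/\Lambda$, and (8) follows from (4).

Adding the elements of $E\setminus N_0$ one at a time in (8) proves Proposition 5. It remains to prove the Claim.

*Proof of the Claim.* We use induction on $|S|$ and, for fixed $S$, on $|K|$. If $K=\emptyset$, then (7) follows from (6) and $Z(S)\ge0$.

Otherwise, let $e$ be the last element in an admissible ordering of $K$, and put $K'=K-e$. Choose a stable flat $N\supseteq N_0\cup K'$ with $e\notin N$. Write $R\ge0$ for the right side of (7). We bound the terms in Lemma 8.

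By induction on $|K|$,
$$zY(K',S)\le(z/\theta)R\le R/2.\tag{9}$$

Now fix a nonempty $B\in\mathcal B_N(\{e\})$ with $B\subseteq S$. Since $B$ misses $N$, we have $N_0\subseteq S\setminus B\subsetneq S$. By induction, (8) holds for all proper subsets of $S$ that contain $N_0$. Hence
$$Z(S\setminus B)\le(1-1/\Lambda)^{-|B|}Z(S).\tag{10}$$

Take $B^*$ and $L^*$ from Lemma 9. The set $L^*\setminus(S\setminus B)$ contains the disjoint sets $L\setminus S$ and $B$. Therefore
$$\Psi(L^*,S\setminus B)\le\Psi(L,S)+h|B^*|-|B|.\tag{11}$$

Use (5) to discard the elements of $B\setminus B^*$. This is allowed because $B\subseteq S\ne E$. Then apply the induction hypothesis to $S\setminus B$, $K\cup B^*$ and $L^*$. With (10), (11) and $\theta\Lambda^h=1$, we obtain
$$\begin{aligned}
Y(K\cup B,S\setminus B)&\le Y(K\cup B^*,S\setminus B)\\
&\le\theta^{|K|+|B^*|}\,\Lambda^{\Psi(L,S)+h|B^*|-|B|}\,(1-1/\Lambda)^{-|B|}Z(S)\\
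&=R\,(\Lambda-1)^{-|B|}.
\end{aligned}$$
The set $K'\cup B^*$ is also admissible, so the same calculation gives
$$zY(K'\cup B,S\setminus B)\le(z/\theta)R\,(\Lambda-1)^{-|B|}\le R\,(\Lambda-1)^{-|B|}.$$

Insert these bounds and (9) into Lemma 8. Since $2/(\Lambda-1)=x/4$,
$$Y(K,S)\le\frac R2+\frac R2\sum_{\emptyset\ne B\in\mathcal B_N(\{e\})}(x/4)^{|B|}.$$
By Lemma 7 with $T=\{e\}$, the last sum is at most $2-1=1$. Thus $Y(K,S)\le R$. $\square$

This completes the proofs of Proposition 5, Theorems 1 and 2, and Corollary 3.

## 5. Hyperplane covers: proof of Theorem 4

Let the hyperplanes be $H_e=\{v:\ell_e(v)=b_e\}$ for $e\in E$, and let $M$ be the rank-$n$ matroid of the linear forms $\ell_e$. Put $d=|E|/n\ge1$ and $z=1/q$. Suppose for a contradiction that $q\ge900d^2$.

**Restricting to a subspace.** Apply Section 3 with $x=2/(3d)$. Since $d\log_2(1+x)<1$, (2) gives $\delta(\emptyset)<\delta(E)$. A flat $N$ minimizing $\delta$ is therefore stable and different from $E$. Put $A=E\setminus N$ and $M'=M/N$.

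By irredundancy, some point $v$ lies in no $H_e$ with $e\in N$. The affine space
$$V=v+\bigcap_{e\in N}\ker\ell_e$$
misses all these hyperplanes. It is therefore covered by the sets $G_e=H_e\cap V$ with $e\in A$. These are affine hyperplanes of $V$, and their normals represent $M'$.

Write $G_D=\bigcap_{e\in D}G_e$, with $G_\emptyset=V$. When $G_D\ne\emptyset$, the form $\ell_f$ is constant on $G_D$ if and only if $f\in\operatorname{cl}_{M'}(D)$.

**A broken-circuit expansion.** We use Whitney's cancellation argument. Order $A$ linearly and write $D_{>f}=\{e\in D:e>f\}$. Call $f\in A$ *active for $D$* if $G_{D_{>f}}\subseteq G_f$. Let $\Delta$ be the family of sets $D\subseteq A$ such that $G_D\ne\emptyset$ and no element is active for $D$.

This family contains $\emptyset$ and is closed under taking subsets. Its members are independent in $M'$: if $G_D\neq\emptyset$, then the least element of any circuit in $D$ is active.

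If $D$ has an active element, add or remove the largest one. This preserves both $G_D$ and the largest active element, so it is a sign-reversing involution. By inclusion–exclusion, the uncovered fraction of $V$ is
$$\sum_{D\in\Delta}(-z)^{|D|}=0.\tag{12}$$

Every minimal set $P\notin\Delta$ is either a circuit of $M'$ or a circuit with one element removed. To see this, note that if $P$ is dependent, then it is a circuit by minimality. If $P$ is independent, then $G_P\ne\emptyset$, so some $f$ is active for $P$. Minimality gives $P=P_{>f}$. Then $f\in\operatorname{cl}_{M'}(P)$; let $C$ be the circuit in $P+f$. The form $\ell_f$ is constant on $G_{C-f}\supseteq G_P$, so $f$ is active for $C-f$. Hence $P=C-f$.

**A maximum principle.** For $K\in\Delta$, let $s_K(D)=1$ if $D\cap K=\emptyset$ and $D\cup K\in\Delta$, and let $s_K(D)=0$ otherwise. Define
$$W(K)=\sum_{D\in\Delta}(-z)^{|D|}s_K(D).$$
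Möbius inversion gives the Kirkwood–Salsburg-type equations
$$W(K)=\sum_{J\in\Delta}\hat s_K(J)(-z)^{|J|}W(J).\tag{13}$$

Suppose that $J\in\Delta$ and $\hat s_K(J)\ne0$. Each $j\in J\setminus K$ is pivotal, so it lies in a minimal set $P\notin\Delta$ with $P\subseteq K\cup J$. This set meets $K$, because $J\in\Delta$. Thus $j$ lies in a circuit $C_j$ of $M'$ that meets $K$ and has at most one element outside $K\cup J$. The set $B=\bigl(\bigcup_jC_j\bigr)\setminus K$ therefore satisfies
$$B\in\mathcal B_N(K),\qquad J\setminus K\subseteq B,\qquad|B|\le2|J\setminus K|.$$

Put $\mu=\max_{J\in\Delta}3^{-|J|}|W(J)|$. We have $\mu>0$, since $W(J)=1$ for every maximal $J\in\Delta$. In (13), use $|\hat s_K(J)|\le2^{|J|}$ and sum over $J\cap K$, over $B$, and over the subsets $J\setminus K$ of $B$. This gives
$$|W(K)|\le\mu\sum_{\substack{J\in\Delta\\ \hat s_K(J)\ne0}}(6z)^{|J|}\le\mu(1+6z)^{|K|}\sum_{B\in\mathcal B_N(K)}\bigl(2\sqrt{6z}\bigr)^{|B|}.$$

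Since $q\ge900d^2$, we have $2\sqrt{6z}\le1/(6d)=x/4$. Lemma 7 now gives
$$|W(K)|\le\mu(2+12z)^{|K|}<\mu\,3^{|K|}\qquad\text{for every nonempty }K\in\Delta.$$
So the maximum defining $\mu$ is attained at $\emptyset$, and $|W(\emptyset)|=\mu>0$. This contradicts (12). $\square$
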